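\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sE}{\mathsf{E}}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Fil}{Fil}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title{Finiteness of the classical $p$-adic families of Bianchi modular forms that do not come from $\Q$}
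\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an imaginary quadratic field and $p\geq5$ a split prime. We prove that at each tame level only finitely many parallel weight $p$-adic families of cusp forms on $\PGL(2)/F$ fail to be twists of base change, and that these have finite degree over weight space. This establishes the prediction of Calegari and Mazur for all families of infinite degree. For Hida families we reduce the prediction to an identity between the two $U$-operators above $p$. No assumption is made on residual representations.
\end{abstract}

\maketitle

\section{Introduction}

Over a totally real field, a $p$-adic family of cusp forms is filled with classical points. Over an imaginary quadratic field $F$ the families are curves over a two-dimensional weight space, while cusp forms exist only in parallel weight, so that a family has no apparent reason to contain many of them. F.~Calegari and B.~Mazur \cite{CM} predicted that the families lying over the parallel weights are those supplied by functoriality, namely twists of base change from $\Q$ and families with complex multiplication (CM). D.~Barrera Salazar and C.~Williams \cite{BW} formulated the corresponding conjecture in finite slope. Calegari and Mazur treated deformations of Artin representations under a transcendence hypothesis. V.~Serban \cite{Ser} showed that a Hida family with infinitely many classical points lies over the parallel weights or over another formal subtorus, and excluded both possibilities by computation in examples. His theorem leaves open where a parallel family comes from.

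In this paper we address that question for forms with trivial central character. We call a cuspidal one-dimensional irreducible component of the eigenvariety which lies over the parallel weights a \emph{classical family}. Its \emph{degree} is its number of sheets over the parallel weights, and may be infinite.

\begin{theorem}\label{thm:main}
Let $F$ be an imaginary quadratic field, let $p\geq5$ be split in $F$, and fix a tame level. Only finitely many classical families of this level are not twists of base change, and each of them has finite degree. In particular, every classical family of infinite degree is a twist of base change.
\end{theorem}

For the ordinary families studied in \cite{Ser} we obtain a local-to-global principle. Write $p=\p\bar\p$.

\begin{theorem}\label{thm:hida}
With $F$ and $p$ as above, an ordinary classical family on which $U_\p^2=U_{\bar\p}^2$ is a twist of base change or has CM.
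\end{theorem}

These results fall short of the whole conjecture. At each level there remain finitely many families of finite degree, and we do not prove that $U_\p^2=U_{\bar\p}^2$ on those without CM. By analogy with the eigencurve (see \cite{HN}) one expects them to be ordinary, which we do not prove either. Nor do we exclude the non-parallel subtori of \cite{Ser}.

The proofs use a second family of functions on the space of Galois representations, besides the Sen weights. The $(\varphi,\Gamma)$-module of a local representation carries a connection, which has an exponent $\theta$ on an annulus. Near a crystalline point, the quadratic part of $\theta^2$ determines the square of the Hecke eigenvalue (Lemma \ref{lem:theta}). A family of infinite degree forces the exponents at $\p$ and $\bar\p$ to agree. It therefore lies in a surface on which the two local representations agree up to twist, and the $p$-adic Langlands correspondence shows that such a surface contains $\gg k$ cusp forms of weight $k$. This is the largest order of growth allowed by W.~Fu's theorem \cite{Fu}. We then view these forms $\ell$-adically for another split prime $\ell$. Their exponents are small integers, and there are so many of them that the exponents at the two places above $\ell$ must be linearly related. Varying $\ell$ gives a global symmetry.

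We use Pa\v sk\=unas' theory \cite{Pas,PT} in the manner of L.~Pan \cite{Pan}, and the microlocalization of Ardakov and Wadsley in the manner of \cite{Fu}. The exponents are those of Christol, Mebkhout and Dwork \cite{Ked}. Our normal forms adapt the iteration of Eliasson \cite{Eli} and Hou--You \cite{HY} for quasi-periodic systems, and Proposition \ref{prop:rigid} ends with an analogue of Privalov's uniqueness theorem. The last step in the proof of Theorem \ref{thm:hida} is H.~Hida's argument on Hecke fields \cite{Hid}.

Section \ref{sec:setup} contains the automorphic input. Section \ref{sec:crit} deduces the theorems from a criterion at one prime, which is proved in Sections \ref{sec:exp} and \ref{sec:proof}.

\section{Setup}\label{sec:setup}

For even $k\geq0$ put $V_k=\mathrm{Sym}^k\otimes\det^{-k/2}$. A \emph{form of weight $k$} is a cuspidal automorphic representation $\pi$ of $\PGL_2(\mathbb A_F)$ contributing to cohomology with coefficients in $V_k\otimes\overline{V}_k$. For $k\neq k'$, the first cohomology with coefficients in $V_k\otimes\overline{V}_{k'}$ embeds in that of the boundary, so its dimension is bounded in terms of the level. The number of CM forms of weight $k$ is also bounded in terms of the level.

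Fix embeddings $\overline\Q\to\overline\Q_\ell$. A form $\pi$ has irreducible $\ell$-adic Galois representations $\rho_\pi$ with cyclotomic determinant \cite{Mok}. At $v\mid\ell$ these are de Rham, with Hodge--Tate weights differing by $k+1$, and their Weil--Deligne representations match $\pi_v$ up to semisimplification \cite{AHTW}. For unramified $\pi_v$ we write $X^2-a_vX+\mathrm Nv$ for the Frobenius polynomial and put
$$e_v(\pi)=(1+\mathrm Nv)^2-a_v^2 .$$
This is non-zero because $\pi_v$ is generic.

Let $c$ be the non-trivial automorphism of $F$. We call $\rho$ \emph{symmetric} if $\tr\rho(g)^2=\tr\rho(g^c)^2$ for all $g\in G_F$. This condition is Zariski closed, and for forms it is preserved by Galois conjugation. A non-CM form is symmetric if and only if $\pi^c$ is a twist of $\pi$, which happens if and only if $\pi$ is a twist of a base change \cite{LR}. We accordingly say that a non-CM family is a twist of base change if it is symmetric. Goursat's lemma gives the following.

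\begin{itemize}
\item[(G)] If $\pi_1,\dots,\pi_r$ are non-CM forms and $\pi_1$ is not a twist of any of the others, then the Zariski closure of the image of $\prod\rho_{\pi_i}$ contains $\SL_2\times1\times\dots\times1$.
\end{itemize}

\subsection{Families}
Let $\cE$ be a union of classical families over one component of the parallel weight space. We use the following standard properties; see \cite{BW}, and \cite{Kis03,KPX} for the last one.
\begin{itemize}
\item[(F1)] $\cE$ is finite over a Fredholm hypersurface. Its points are determined by their weight, their Galois pseudo-representation and their $U_\p$- and $U_{\bar\p}$-eigenvalues.
\item[(F2)] Outside a discrete set, a point of integral weight $k$ whose slopes are small compared with $k$ comes from a form unramified at $p$. Each such form gives at most four points.
\item[(F3)] At every point the two local representations at $p$ are trianguline, with parameters given by the weight and the $U$-eigenvalues up to algebraic characters.
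\end{itemize}
Let $B$ be a disc around a $p$-adic integer weight. If a union of components of $\cE|_B$ has degree greater than $4b$, then by (F1) and (F2) it contains more than $b$ forms unramified at $p$ in each of infinitely many weights. This remains true after deleting a discrete set.

\subsection{Completed cohomology}
Fix a split prime $\ell\geq5$, possibly equal to $p$, with places $v,\bar v$, and a level away from $\ell$. Put $G=\PGL_2(\Q_\ell)$ and $K=\PGL_2(\Z_\ell)$, and let $K_n$ be the principal congruence subgroups. Coefficients lie in a large finite extension $L/\Q_\ell$ with integers $\cO$.

Let $\mathcal F$ be the set of forms of the given tame level which are principal series at $v$ and $\bar v$. Let $\T\subset\prod_{\mathcal F}\overline\Z_\ell$ be the closed $\cO$-subalgebra generated by the good Hecke operators. It is a quotient of a finite product of pseudo-deformation rings. Let $X$ be its rigid generic fibre. A point $y\in X$ has semisimple local representations $\rho_{y,v}$ and $\rho_{y,\bar v}$.

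\begin{lemma}\label{lem:affinoid}
The forms in $X$ of a fixed level at $\ell$ lie in one affinoid subdomain. A curve in this affinoid contains boundedly many of them in each large weight.
\end{lemma}

\begin{proof}
We may assume that the level at $\ell$ is contained in $K_1\times K_1$. The coefficient systems are then trivial modulo $\ell$. So if $t$ lies in a maximal ideal of the Hecke algebra, a power $t^m$ independent of $k$ kills the localized cohomology modulo $\ell$, and $|t(\pi)|^m\leq|\ell|$. The discriminant of the Sen polynomial is an analytic function with value $(k+1)^2$ at $\pi$. On each component of a curve it is either constant or has bounded fibres.
\end{proof}

The locally algebraic vectors in the completed cohomology $\widetilde H^1$ compute the classical first cohomology \cite{Em06}. Let $\Pi\subset\widetilde H^1$ be the closure of those coming from $\mathcal F$. It is an admissible unitary representation of $G\times G$ with a faithful action of $\T$.

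We recall Pa\v sk\=unas' theory \cite{Pas,PT}, and refer to \cite[\S3]{Pan} for products of copies of $G$. A block has a projective generator $\sP$. The ring $\sE=\mathrm{End}(\sP)$ is finite over the local pseudo-deformation ring $R$, and the dual of the block is equivalent to the category of compact $\sE$-modules. If $x\in\Spec R[1/\ell]$ is absolutely irreducible, the completion of $\sE[1/\ell]$ at $x$ is a matrix algebra over $\widehat R_x$. There is then one irreducible Banach representation over $x$, and it contains each irreducible locally algebraic representation of $K$ at most once. If $x$ is reducible, the irreducible representations over $x$ are the constituents of the two associated unitary principal series. In all cases the infinitesimal character is given by the Sen weights \cite{Dos}.

The dual of the unit ball of $\Pi$ thus corresponds to a module $\sm$, which is finite over $R\widehat\otimes R$ by admissibility. This ring acts through the map $R\widehat\otimes R\to\T$ defined by the Galois representations. Indeed, the two actions agree on the closure of each locally algebraic principal series, by the results of Berger--Breuil and Breuil--Emerton (see \cite[\S3.5]{Pan}), and these span a dense subspace. So $\sm$ is a finite faithful $\T$-module. It follows that for every $y\in X$ the eigenspace $\Pi[y]$ contains, after extension of scalars, a product $\Pi_1\widehat\otimes\Pi_2$ of irreducible representations over $\rho_{y,v}$ and $\rho_{y,\bar v}$.

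\begin{prop}\label{prop:countable}
For all but finitely many $k$, there are only countably many $y\in X(\overline\Q_\ell)$ such that $\rho_{y,\bar v}$ is crystalline of weight $k$ and $\rho_{y,v}$ has the same Sen weights. The same holds with $v$ and $\bar v$ exchanged.
\end{prop}

\begin{proof}
Take $\Hom_K(V_k,\Pi)$ in the factor $\bar v$. This is an admissible representation of the factor $v$, in which $V_{k'}|_{K_1}$ has bounded multiplicity as $k'\to\infty$. Its dual is therefore torsion over $\cO[[K_1]]$.

The ordinary part of $\Pi$ at $\bar v$ is admissible for the product of $G$ and the diagonal torus \cite{Em10}. By Hida's control theorem, its eigenspaces of regular dominant weight consist of vectors which are algebraic for the Iwahori subgroup at $\bar v$. Their duals are torsion for the same reason as before. Hence the dual of the ordinary part is torsion, and so are the duals of all but finitely many of its weight spaces.

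Let $W$ be the sum of $\Hom_K(V_k,\Pi)$ and the two weight spaces attached to reducible crystalline representations of weight $k$. For large $k$ its dual $W^*$ is torsion. Each $y$ in the statement gives an infinite-dimensional closed subrepresentation $W_y\subset W[y]$, on which the Casimir element $\Omega$ acts by a scalar $\omega$ depending only on $k$. It suffices to count the $y$ defined over one finite extension of $L$. Then $W^*$ surjects onto every finite direct sum of the $W_y^*$.

Let $\widehat U_n$ be the completed enveloping algebra attached to $K_n$. The Iwasawa algebra of $K_n$ injects into the two-dimensional domain $\widehat U_n/(\Omega-\omega)$ \cite[Theorems 4.6 and 5.4]{AW14}. So the finitely generated module $(\widehat U_n/(\Omega-\omega))\otimes W^*$ has dimension at most one. By additivity of multiplicities, only finitely many of the $\widehat U_n\otimes W_y^*$ have positive dimension. Each of them has positive dimension for large $n$ \cite[\S10]{AW13}, and the result follows.
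\end{proof}

For an unramified character $\eta$ with $\eta^2=1$, let $X^\eta\subset\Spec\T[1/\ell]$ be the reduced closed subscheme on which $\rho_{y,\bar v}\cong\rho_{y,v}\otimes\eta$.

\begin{prop}\label{prop:many}
Let $Z\subset X^\eta$ be closed and reduced.
\begin{enumerate}
\item If $Z$ is irreducible of dimension at least two, then $\dim Z=2$, and for all large even $k$ it contains $\gg k$ forms of weight $k$ and level $K_1\times K_1$.
\item If $\dim Z\leq1$ and $k$ is fixed, then $\sum\dim\pi_v^{K_n}=O(\ell^{2n})$, where the sum is over the $\pi\in\mathcal F$ of weight $k$ lying on $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sm_Z$ be the restriction of $\sm$ to the closure of $Z$ in $\Spec\T$. Put $\sN=\sm_Z\widehat\otimes_{\sE}\sP$, using the factor $v$ only. For a representation $\sigma$ of $K$ put $\sP(\sigma)=\sP\widehat\otimes_{\cO[[K]]}\sigma$.

We first show that $\sN$ is finite over $\cO[[K]]$. Otherwise, for some Serre weight $\sigma$, the support of $\sm_Z\otimes\sP(\sigma)$ contains a non-closed point $\mathfrak q$. We claim that every simple module over the fibre of $\sE$ at $\mathfrak q$ has non-zero tensor product with $\sP(\sigma')$ for some Serre weight $\sigma'$. For a supersingular block this is clear, as $\sE=R$. For the other blocks, the compact induction of $\sigma$ is generically a family of tamely ramified principal series, so the local pseudo-representation at $\mathfrak q$ is a sum of two tamely ramified characters. By \cite[Theorem 1.4]{PT} the simple modules correspond to these two characters. Each comes from a family of principal series whose restriction to $K$ is constant, and so contains a Serre weight. This proves the claim. Since $Z\subset X^\eta$, the claim also holds at $\bar v$. Thus some $\sm\otimes\sP(\sigma')\otimes\sP(\sigma'')$ has infinite length, contradicting the admissibility of $\Pi$.

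Let $\sN^*$ be the admissible Banach representation dual to $\sN$, and let $z_k$ be the number of forms of weight $k$ and level $K_1\times K_1$ on $Z$. We show that
\begin{equation}\label{eq:mult}
\dim\Hom_{K_1}(V_k,\sN^*)\ll z_k+1 .
\end{equation}
The points with reducible local representation contribute a bounded amount, since the ordinary part of $\sN^*$ is admissible. Let $y$ have irreducible local representation $x$, and let $\sigma=V_k\otimes\tau$ with $\tau$ an irreducible representation of $K/K_1$. Under Morita equivalence, $\sP(\sigma)$ corresponds near $x$ to a cyclic module $\widehat R_x/I$. The generalized $y$-eigenspace of $\Hom_K(\sigma,\sN^*)$ therefore corresponds to $\sm_{Z,y}/I$. The two copies of $I$, at $v$ and at $\bar v$, generate the same ideal on $Z$. So $\sm_{Z,y}/I$ also corresponds to a subspace of $\Hom_{K\times K}(\sigma\boxtimes\sigma,\Pi)$. If it is non-zero, then $y$ is a cusp form, and $\T$ acts on it semisimply. Its dimension is then bounded by the number of generators of $\sm$. This proves \eqref{eq:mult}.

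In case (1), choose a maximal chain of irreducible closed subsets of $Z$, ending at a point over which there is no finite-dimensional Banach representation. At each step, remove the torsion from the module and divide by a non-zero function vanishing on the next subset. The cokernel of an injective endomorphism has smaller canonical dimension, and the last module has dimension at least one. Hence $3\geq\dim\sN[1/\ell]\geq\dim Z+1$. So $\dim Z=2$ and $\sN$ has positive rank over $\cO[[K_1]]$. The left side of \eqref{eq:mult} is then at least $k+1$.

In case (2), $z_k$ is bounded by Lemma \ref{lem:affinoid}, so $\sN$ is torsion by \eqref{eq:mult}. Therefore $\dim\Hom_{K_n}(V_k,\sN^*)=O(\ell^{2n})$ \cite{Har}. Each $\pi$ in the sum gives a copy of $\pi_v\otimes V_k$ in its eigenspace in $\sN^*$.
\end{proof}

\section{A criterion at one prime}\label{sec:crit}

The following is the main technical result of the paper. We write $\Sigma_k$ for the set of members of $\Sigma$ of weight $k$.

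\begin{prop}\label{prop:crit}
Let $\ell\geq5$ split into $v,\bar v$, and let $\Sigma$ be a set of forms of a fixed level prime to $\ell$. Assume one of the following:
\begin{enumerate}
\item $\#\Sigma_k\gg k$ for all large even $k$;
\item $\ell=p$, and $\Sigma$ consists of the forms unramified at $p$ on a union $\cE$ of classical families of infinite total degree, with a discrete subset of $\cE$ deleted.
\end{enumerate}
Then there is $a\in\Q^\times$ such that the number of $\pi\in\Sigma_k$ with $e_v(\pi)=a^2e_{\bar v}(\pi)$ is unbounded. In case (2) one may take $a=1$.
\end{prop}

We assume this for the rest of the section, and form $\T$ and $X^\eta$ at the prime $p$.

\begin{theorem}\label{thm:surface}
Every irreducible component $Z$ of $X^\eta$ of dimension at least two is symmetric.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:many}, $Z$ is a surface, and its forms of level $K_1\times K_1$ satisfy hypothesis (1) at almost every split $\ell$. By Lemma \ref{lem:affinoid}, a subset with unboundedly many members in a single weight is Zariski dense in $Z$. So for almost every split $\ell$ the function $e_v/e_{\bar v}$ is constant on $Z$.

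Let $\rho_1,\rho_2$ come from non-CM forms on $Z$ of different weights, and put $e(h)=(1+\det h)^2-\tr(h)^2$. Chebotarev's theorem gives
$$e(\rho_1(g))\,e(\rho_2(g^c))=e(\rho_1(g^c))\,e(\rho_2(g))\qquad(g\in G_F).$$
The weights show that $\rho_1$ is not a twist of $\rho_2$ or $\rho_2^c$. If it were not a twist of $\rho_1^c$, then by (G) we could vary $\rho_1(g)$ by $\SL_2$ in this identity and keep the other three matrices fixed. That would force $e(\rho_2(g^c))=0$ for all $g$, which is false. So the non-CM forms on $Z$ are symmetric, and they are Zariski dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The CM families have finite total degree, since there are boundedly many CM forms of each weight. Suppose that the non-symmetric families have infinite total degree. Their symmetric points form a discrete set, which we delete. Proposition \ref{prop:crit} yields unboundedly many non-symmetric forms of a single weight, unramified at $p$, with $a_\p^2=a_{\bar\p}^2$. The semisimplification of a two-dimensional crystalline representation of $G_{\Q_p}$ with distinct weights is determined by its weights and its Frobenius polynomial. So these forms lie on the two schemes $X^\eta$. By Theorem \ref{thm:surface} they lie on components of dimension at most one, contrary to Lemma \ref{lem:affinoid}.
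\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hida}]
Suppose that the family is not symmetric. Fix a classical weight $k$ of the family, and let $\pi_n$ be a specialization of weight $k$ whose finite order character at $p$ has order $p^n$. For large $n$ this form is not symmetric. Its components at $\p$ and $\bar\p$ are principal series which differ by an unramified $\eta$ with $\eta^2=1$. All its Galois conjugates share these properties, so they lie on the components of $X^\eta$ of dimension at most one. For each of them the space of $K_{n+1}$-fixed vectors at $\p$ has dimension at least $p^n$. By Proposition \ref{prop:many}(2), the Hecke field of $\pi_n$ has degree $O(p^n)$. It contains $\Q(\mu_{p^n})^+$, so it generates an extension of $\Q(\mu_{p^\infty})$ of bounded degree.

We now follow \cite{Hid}. For a prime $l>\max(d,p)$ there are, up to roots of unity, finitely many Weil $l$-numbers of given weight and of degree at most $d$ over $\Q(\mu_{p^\infty})$ \cite[\S2]{Hid}. Let $\beta$ be a Frobenius eigenvalue of the family at a place above a large split prime $l$. It lies in a finite extension of the weight algebra. Its values at the $\pi_n$ are Weil numbers up to a fixed power of $l$ \cite{BCGNT}. So there is a constant $\beta_0$ such that $\beta/\beta_0$ is a $p$-power root of unity at infinitely many $\pi_n$. A formal curve in $\widehat{\mathbb G}_m^2$ which is irreducible and has infinitely many torsion points is a torsion translate of a subtorus, after extension of scalars \cite{Ser18}. Applying this to the weight and $\beta/\beta_0$, we see that $\beta/\beta_0$ is a root of unity at every $\pi_n$.

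The Frobenius eigenvalues of $\pi_n$ and $\pi_{n'}$ thus agree up to roots of unity. These lie in a fixed $p$-adic field, so $\tr\rho_{\pi_n}(g^m)=\tr\rho_{\pi_{n'}}(g^m)$ for some $m\geq1$ and all $g$. If neither form has CM, (G) shows that they are twists of each other, necessarily by a quadratic character. This is impossible for $n\neq n'$. So almost all $\pi_n$ have CM, and so does the family.
\end{proof}

\section{Exponents of connections on an annulus}\label{sec:exp}

In this section spaces are Berkovich spaces over $\C_\ell$. For a Laurent series $f=\sum f_mz^m$ whose coefficients are functions on a reduced affinoid $Y$, put $|f|_\sigma=\max_m|f_m|e^{\sigma|m|_\infty}$. Let $\partial=z\,d/dz$. A \emph{connection} is an operator $\partial-M$, where $M$ is a $2\times2$ matrix of such series with trace zero. Gauge transformations have determinant one. We allow those whose exponents all lie in $\frac12+\Z$, and we allow the annulus to shrink around $|z|=1$.

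For $\Lambda\in\mathfrak{sl}_2$ put $q(\Lambda)=-4\det\Lambda$. A point of $Y$ is \emph{regular} if, \'etale locally near it, the connection is equivalent to one with matrix $\Lambda$ independent of $z$, where $q(\Lambda)=\theta^2$ and $\theta$ is at positive distance from $\Z$. The \emph{exponent} $\theta$ is unique up to sign and integers. So $(d\theta)^2$ is an analytic tensor on the open set of regular points.

An \emph{$N$-normal form} is a gauge in which
$$M=\Lambda+P,\qquad\Lambda\text{ is independent of }z,\qquad|\Lambda|\leq N,\qquad|P|_\sigma\leq N^{-1000},$$
with $N^{-1/4}\leq\sigma\leq1$. Here $N$ is always a large power of $\ell$. We put $\lambda=q(\Lambda)$.

\begin{lemma}\label{lem:step}
Suppose given an $N$-normal form on $Y$.
\begin{enumerate}
\item Suppose that at some point $(\partial-M)f=\frac\vartheta2f$ with $f\neq0$ and $|\vartheta|\leq1$. If $z^{n/2}$ carries a largest coefficient of $f$, then $|\lambda-(n-\vartheta)^2|\leq N^{-999}$ there.
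\item A point at which $|\lambda-m^2|\geq N^{-30}$ for all $m\in\Z$ is regular, with $\theta^2=\lambda+O(N^{-500})$.
\item Suppose that $\lambda$ maps $Y$ into a closed disc $D$ of radius $N^{-10}$ around the square of an integer. Then there is a new gauge $\Lambda^+ +P^+$ with $|\Lambda^+|\leq\max(1,|\Lambda|)$ and $|P^+|_{\sigma-N^{-1/2}}\leq e^{-\sqrt N}$. If $D$ contains no $m^2$ with $1\leq m\leq N$, then $\lambda^+=\lambda+O(N^{-500})$. If it contains such an $m^2$, then $\lambda^+=(w-m)^2+O(N^{-500})$, where $w$ is the square root of $\lambda$ near $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the matrix $(n-\vartheta)/2-\Lambda$ shrinks that coefficient by a factor $N^{-1000}$. Take its determinant.

Put $\mathcal L=\partial-\ad\Lambda$. Suppose that $\mathrm{pr}$ is a projector commuting with $\mathcal L$, and that both $\mathrm{pr}$ and the inverse of $\mathcal L$ on its image have norm at most $N^{100}$. The gauge transformation $\exp W$ changes $M$ to $\Lambda+P+\mathcal LW+O(|W||P|+N|W|^2)$. The contraction principle gives $W=O(N^{-800})$ for which the new matrix is $\Lambda+P_1$, with $\mathrm{pr}\,P_1=0$ and $P_1=O(N^{-700})$.

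For (2), let $\mathrm{pr}$ be the off-diagonal part with respect to the eigenlines of $\Lambda$. The new connection is diagonal. Its non-constant terms are removed by integration on a smaller annulus.

In the first case of (3), let $\mathrm{pr}$ select the terms $z^j$ with $0<|j|_\infty\leq N$. On these $\mathcal L$ has determinant $j(j^2-\lambda)$, of absolute value at least $N^{-11}$. Add the constant term of $P_1$ to $\Lambda$. The rest satisfies the required bound.

In the second case $|w-m|\leq N^{-9}$, and the eigenprojectors $\epsilon_\pm$ of $\Lambda$ have norm at most $N^2$. On the terms $z^j$ the eigenvalues of $\mathcal L$ are $j$ and $j\pm w$. Let $\mathrm{pr}$ select all eigenspaces with $|j|_\infty\leq N^2$, except the three with eigenvalues $0$ and $\pm(m-w)$. Then apply the gauge transformation $z^{-m/2}\epsilon_+ +z^{m/2}\epsilon_-$. It makes the three exceptional terms constant, replaces $w$ by $w-m$, and shifts the other exponents by at most $N$. The bounds follow.
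\end{proof}

\begin{lemma}\label{lem:dwork}
Let $x\in Y$ be a limit of rigid points at which a given connection is trivial on a fixed annulus. After restricting to a subannulus and rescaling $z$, there is a normal form on a neighbourhood of $x$.
\end{lemma}

\begin{proof}
The Dwork--Robba bounds on the Taylor coefficients of the solutions \cite[Chapter 18]{Ked} are uniform at these rigid points, so they hold at $x$. The connection at $x$ thus satisfies the Robba condition. By the existence of exponents \cite[\S13.5]{Ked}, for each $m$ there is a matrix $S_m$ with $|S_m|\leq e^{O(m)}$ and $|\det S_m|\geq1$ on each circle of a fixed subannulus, whose columns are eigenvectors for the action of $\mu_{\ell^m}$ by parallel transport.

By convexity, $\det S_m$ is a unit on some subannulus $|\log|z||\leq\sigma$ with $\sigma\asymp1/m$, after rescaling $z$. Divide one column by it. In the resulting basis the connection matrix has norm $e^{O(m)}$. Its diagonal entries are series in $z^{\ell^m}$, and its other entries are $z^{\pm d}$ times such series, with $|d|_\infty\leq\ell^m/2$. After applying $\mathrm{diag}(z^{-d/2},z^{d/2})$, the non-constant part satisfies $|P|_{\sigma/4}\leq e^{O(m)-\sigma\ell^m/4}$. For large $m$ this is a normal form at $x$, with room to spare. Approximate the gauge transformation by one defined near $x$.
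\end{proof}

\subsection{Cells}
Let $C$ be a smooth connected affinoid curve with an $N_0$-normal form. Let $N_{j+1}$ be the largest power of $\ell$ below $\exp(N_j^{1/3})$, and put $r_j=N_j^{-10}$. We regard $C$ as the cell of level $-1$. Suppose that a cell of level $j-1$ carries an $N_j$-normal form, with function $\lambda_j$. Its \emph{cells of level $j$} are the connected components of the sets $\lambda_j^{-1}(D)$, where $D$ is a disc of radius $r_j$ around the square of an integer. Lemma \ref{lem:step}(3) gives each of them an $N_{j+1}$-normal form. The widths of the annuli stay bounded below.

Let $\cR$ be the compact set of points lying in cells of all levels. By parts (1) and (2) of Lemma \ref{lem:step}, its complement is exactly the regular locus.

\begin{lemma}\label{lem:dich}
If $C$ has a regular point, then $\cR$ consists of rigid points. In particular the regular locus is connected.
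\end{lemma}

\begin{proof}
Otherwise there is a short segment $[0,s_*]$ in $C$, parametrized by length, which meets $\cR$ only at $0$, and such that each compact subinterval of its interior is the skeleton of an annulus. Let $C_j$ be the cell of level $j$ containing $0$, and let $c_j$ be the centre of its disc. For large $j$ the segment first leaves $C_j$ at a point $s_j$, which $\lambda_j$ maps to the Gauss point of that disc. Then $\lambda_{j+1}$ maps $s_j$ to the Gauss point of a disc of radius at least $r_j^2$. In particular $0<s_{j+1}<s_j$.

By the maximum principle, the cells contain the annuli along these subsegments. So $f_j=\log|\lambda_j-c_j|$ is convex on $(0,s_{j-1}]$. Let $m_j$ be its largest slope. Comparing the dominant terms of the Laurent expansions at $s_j$ by Lemma \ref{lem:step}(3) gives $m_{j+1}\leq2m_j$. But $f_{j+1}(s_j)-f_{j+1}(s_{j+1})\geq\log(r_j^2/r_{j+1})$, which grows faster than $2^j$.
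\end{proof}

Assume from now on that $C$ has a regular point. For large $j$ the cells avoid the boundary of $C$, so that $\lambda_j:C_j\to D$ is finite, of degree $d$ say. Define the \emph{mass} of $C_j$ as $d$ times the Haar measure of $\{w\in\Z_\ell:w^2\in D\}$. In the first case of Lemma \ref{lem:step}(3), $\lambda_{j+1}$ has degree $d$ onto $D$. In the second it has degree $2d$ onto the disc of radius $(r_j/|m|)^2$ around $0$, and the Haar measure is halved. So mass is additive, and defines a finite measure $\nu$ on $\cR$.

Call $C_j$ \emph{simple} if $D$ contains no $m^2$ with $0\leq m\leq N_j$ and $d=1$. A simple cell is a disc, with coordinate $w_j=\sqrt{\lambda_j}$, and $w_{j+1}=w_j+O(N_j^{-400})$ on it.

\begin{lemma}\label{lem:simple}
For $\nu$-almost every point, the cells of all large levels containing it are simple.
\end{lemma}

\begin{proof}
The cells of level $j-1$ have total degree at most $N_{j-1}^{O(1)}$. So the cells of level $j$ which fail the first condition have mass at most $N_{j-1}^{O(1)}N_jr_j^{1/2}$. This is summable, so almost every point fails that condition only finitely often. The cells containing such a point shrink to it by Lemma \ref{lem:dich}. They are eventually discs, and their degrees are eventually a constant $d$.

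Suppose that $d\geq2$, and rescale $C_j$ and its image to unit discs. Since $w_j$ also has degree $d$ on the much larger disc $C_{j-1}$, the function $w_{j+1}$ is a polynomial of degree $d$ up to $o(1)$. Its derivative thus has norm at least $|d|$ and fewer than $d$ zeros. On a subcell of degree $d$ the derivative is $o(1)$, so such a subcell is within $o(1)$ of one of these zeros. These subcells carry a proportion $o(1)$ of the mass of $C_j$. Hence the points with eventual degree $d$ form a null set.
\end{proof}

We say that a non-zero horizontal section $f$ has \emph{slope $O(k)$} if the logarithm of its norm varies by $O(k)$ over the circles of the given annulus.

\begin{prop}\label{prop:rigid}
Let $\nabla,\nabla'$ be connections on $C$ in $N_0$-normal form, each with a regular point. Suppose that for infinitely many $J$ we are given $k\asymp N_J^{1/2}$, perturbations of $\nabla$ and $\nabla'$ of norm $O(1/k)$, and a set $\Sigma_J$ of $\gg k$ rigid points at which both perturbed connections have a horizontal section of slope $O(k)$. Then there is $a\in\Q^\times$ such that $(d\theta')^2=a^2(d\theta)^2$ wherever $\nabla$ and $\nabla'$ are both regular.
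\end{prop}

\begin{proof}
\emph{Step 1: counting.} The gauge transformations leading to the $N_{J-1}$-normal forms have norm $e^{O(N_{J-2})}$. So they also give $N_{J-1}$-normal forms of the perturbed connection, with the same $\Lambda$. We keep the cells of level at most $J-1$, and from there on we apply Lemma \ref{lem:step}(3) to the perturbed connection. In the next gauge the sections still have slope $O(k)$. By convexity and Lemma \ref{lem:step}(1), each $s\in\Sigma_J$ lies in a cell of level $J-1$ and satisfies
\begin{equation}\label{eq:index}
|\lambda_J(s)-n^2|\leq N_J^{-999}\qquad\text{for an integer $n$ with }|n|_\infty=O(k).
\end{equation}

Let $\lambda_J$ have degree $d$ on this cell. We claim that at most $2d$ of its points in $\Sigma_J$ share a value of $n^2$. If $n\neq0$, the next step is in the second case of Lemma \ref{lem:step}(3), with $m=|n|_\infty$. After it, the integer attached to each of these points is $O(k)$ and $\ell$-adically smaller than $N_J^{-8}$, so it is zero. All later steps are in the first case and preserve this. Thus for all large $j$ our points lie in an affinoid on which $\lambda_{j+1}$ is finite, of a fixed degree $d'\leq2d$, over the disc of radius $r_j$ around $0$, and they satisfy $|\lambda_{j+1}|\leq r_{j+1}$. Choose a function of norm at most one on $C$ which separates them. Its characteristic polynomial, specialized at $\lambda_{j+1}=0$, is monic of degree $d'$ and is $O(r_{j+1}/r_j)$ at each of their values. Letting $j\to\infty$ proves the claim.

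Summing over $n$, a cell of level $J-1$ contains $O(k\cdot\text{mass})$ points of $\Sigma_J$. So every weak limit of the measures $k^{-1}\sum_{s\in\Sigma_J}\delta_s$ is $O(\nu)$. The same holds for $\nabla'$, whose data we mark with a prime.

\emph{Step 2: the derivative is rational.} By Step 1 and Lemma \ref{lem:simple}, there are a level $i$ and cells $C_i$, $C_i'$ with the following property. For infinitely many $J$, their intersection contains $\gg k$ points of $\Sigma_J$ whose cells of levels $i,\dots,J-1$ are simple for both connections. Keep only these points, and use the coordinate $y=w_i$. Along such chains of cells, the $w_j$ are isometries and the $w'_j$ are similarities of one fixed ratio. The derivatives $g_j=dw'_j/dw_j$ satisfy $g_{j+1}-g_j=O(N_j^{-300})$.

By \eqref{eq:index}, $w_J(s)$ and $w'_J(s)$ are within $N_J^{-900}$ of integers $n(s)$ and $n'(s)$ of size $O(k)$. Each value of $n(s)$ occurs at most twice. Choose $m$ such that $\ell^m$ is of the order of a small constant times $k$. By the pigeonhole principle, $\gg k$ of our points $s$ have a companion $s_1$ with $n(s_1)\neq n(s)$ and $n(s_1)\equiv n(s)\bmod\ell^m$. The two points are then within $\ell^{-m}$ of each other, and lie in the same cells of level $J-1$. As these cells have radius $k^{-o(1)}$,
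$$g_J(s)=\frac{n'(s_1)-n'(s)}{n(s_1)-n(s)}+o(1).$$
The numerator and denominator are integers of size $O(k)$ divisible by $\ell^{m-O(1)}$. So the fraction lies in a finite subset of $\Q^\times$ independent of $J$. We may keep $\gg k$ points for which it has one value $a$.

Let $\cK$ be the set of limit points of these as $J\to\infty$. It is compact, and $\nu(\cK)>0$ by Step 1. Its points lie in simple cells of all levels $j\geq i$ for both connections, and $g_j\to a$ uniformly on it. The function $\lim w_j$ maps $\cK$ isometrically onto a subset of $\Z_\ell$ of positive Haar measure.

\emph{Step 3: continuation.} Put $\Psi=(d\theta'/dy)^2-a^2(d\theta/dy)^2$, an analytic function on the connected set $C\setminus(\cR\cup\cR')$. Let $\mathcal T$ be the set of discs of radius $\ell^{-m}$, for $m\geq m_0$, which meet $\cK$. We take $m_0$ large.

Let $\Delta\in\mathcal T$, and let $C_{j-1}$ be the smallest cell containing it. Define the \emph{children} of $\Delta$ to be its $\ell$ subdiscs of radius $\ell^{-m-1}$ whose images under $w_j$ meet $\Z_\ell$. They contain $\cR\cap\Delta$, by Lemma \ref{lem:step}(2). The corresponding coordinate for $\nabla'$ equals $aw_j$ plus a constant, up to $o(\ell^{-m})$. Since $a\in\Q_\ell$ and $\Delta$ meets $\cR\cap\cR'$, the children also contain $\cR'\cap\Delta$. Lemma \ref{lem:step}(2) shows further that $\Psi=o(1)$ at the Gauss points of $\Delta$ and of its children, uniformly as $m\to\infty$.

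Suppose that $\Psi\neq0$, and let $h(\Delta)$ be the value of $\log|\Psi|$ at the Gauss point of $\Delta$. It is finite. The outgoing slopes of $\log|\Psi|$ at that point sum to zero, and they are non-positive in the directions of the residue discs which miss $\cR\cup\cR'$. Using convexity along the remaining directions, we find for $m>m_0$ that $h(\Delta)$ is at most the mean of $h$ over the parent and the $\ell$ children of $\Delta$.

Run the simple random walk on this $(\ell+1)$-regular tree, and stop it when it reaches depth $m_0$ or leaves $\mathcal T$. Along the walk $h$ is a submartingale which is bounded above. Start at a small disc around a density point of $\cK$. The walk is then unlikely to reach depth $m_0$. It is also unlikely to leave $\mathcal T$: the unstopped walk is unlikely to converge to an end outside $\cK$, and having entered a branch outside $\mathcal T$ it stays there with probability $1-1/\ell$. So with positive probability the walk never stops, and then $h\to-\infty$. This contradicts the submartingale inequality.
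\end{proof}

\section{Proof of the criterion}\label{sec:proof}

Let $V$ be a family of two-dimensional representations of $G_{\Q_\ell}$ with cyclotomic determinant over a quasi-compact space. Its $(\varphi,\Gamma)$-module $\bD$ is a vector bundle over the product of that space with an annulus $r\leq|T|<1$ \cite{KPX}. Put $t=\log(1+T)$. The Lie algebra of $\Gamma$ acts by an operator $\nabla_\Gamma$, and $\nabla_\Gamma\,dt/t$ is a connection with poles at the zeros of $t$. Let $A_n$ be the open annulus between the circles through $\zeta_{\ell^n}-1$ and $\zeta_{\ell^{n+1}}-1$. We fix a large $n$ and restrict the connection to a closed subannulus of $A_n$, with coordinate $z$ proportional to $T$. Its determinant is trivial, so locally on the base we are in the situation of Section \ref{sec:exp}.

At a crystalline point of weight $k$, the space $D_{\mathrm{cris}}\subset\bD[1/t]$ trivializes the connection \cite{Ber}. An eigenvector $f$ of $\varphi$ in it has slope $O(k)$, uniformly in the point. Indeed, $t^{k+1}f$ is a section of $\bD$. After embedding $\bD$ in a free module over a large closed annulus, the logarithm of its norm is a convex function of $\log|T|$. This function changes by $O(k)$ from a circle to its Frobenius preimage, since the eigenvalue has valuation $O(k)$. Convexity then bounds its slopes in between.

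Write $\kappa$ for the difference of the Sen weights, so that $\kappa=k+1$ in weight $k$. Let $V_0$ be irreducible and crystalline of weight $k$, with $e=(\ell+1)^2-a_\ell^2\neq0$. Its deformation ring with fixed determinant is formally smooth of dimension three, and the crystalline deformations form a smooth curve. Over an Artinian quotient we can integrate step by step to make the connection matrix a constant $\Lambda$ with entries in the maximal ideal. This $\Lambda$ is unique up to conjugation. Pull-back by Frobenius multiplies it by $\ell$. Hence $\Theta=\ell^{-2n}q(\Lambda)$ is independent of $n$, and defines an element of the deformation ring.

\begin{lemma}\label{lem:theta}
Put $\delta=\kappa-k-1$. The ideal of the crystalline curve has generators $\delta,u$ such that
$$\Theta=u^2+h\delta^2,\qquad h(V_0)=(\ell-1)^2/e .$$
\end{lemma}

\begin{proof}
The matrix $\Lambda$ vanishes on the crystalline curve, so $\Theta$ lies in the square of its ideal. We compute the quadratic part. Put $W=D_{\mathrm{cris}}(\ad^0V_0)$. A tangent vector $\xi\in H^1(G_{\Q_\ell},\ad^0V_0)$ changes $\nabla_\Gamma$ by a section $b$ of $\ad^0\bD$. We regard $b\,dt/t$ as a meromorphic form with values in $W$. To first order, $-\Lambda$ is its residue $b_n$ on $A_n$.

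Since $\varphi$ commutes with $\nabla_\Gamma$, the form $(\varphi b-b)\,dt/t$ is exact. As Frobenius has degree $\ell$, this gives $b_n=\ell\varphi(b_{n-1})$. Let $\zeta$ be a primitive $\ell^n$-th root of unity. The residue at $\zeta-1$ is $\varphi^n(\beta)$, where $\beta\in\Fil^0W$ is the constant term of the localization of $b$ in $D^+_{\mathrm{dif}}$. It is independent of $\zeta$, because $\gamma b-b$ lies in the image of $\nabla_\Gamma$ for $\gamma\in\Gamma$. The residue theorem now gives
$$(1-\ell^{-1}\varphi^{-1})\,b_n=\ell^n(1-\ell^{-1})\,\varphi^n(\beta).$$
Up to sign, $\xi\mapsto\beta$ is the dual exponential. Its kernel is $H^1_g=H^1_f$, so it identifies $H^1/H^1_f$ with the plane $\Fil^0W$. The eigenvalues of $\beta$ are the variations of the Sen weights, so $q(\beta)=d\kappa(\xi)^2$.

Let $\mu^{\pm1},1$ be the eigenvalues of $\varphi$ on $W$, so that $(\ell-\mu)(\ell-\mu^{-1})=e$. Let $\Phi\in W$ be the trace-free part of the crystalline Frobenius of $V_0$. The operator $\varphi$ is orthogonal for $q$, and $\varphi+\varphi^{-1}-\mu-\mu^{-1}$ has rank one, with image spanned by $\Phi$. This also holds when $\varphi$ is unipotent. Therefore
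$$\ell^{-2n}q(b_n)=\frac{(\ell-1)^2}{e}\,q(\beta)+c_0\tr(\Phi\beta)^2\qquad\text{with }c_0\neq0 .$$
As $V_0$ is irreducible, weak admissibility shows that its Hodge line is not stable under Frobenius. So $\tr(\Phi\beta)\neq0$ for non-zero nilpotent $\beta\in\Fil^0W$. The linear forms $\tr(\Phi\beta)$ and $d\kappa$ are thus independent, and completing the square proves the lemma.
\end{proof}

\subsection{Surfaces through the classical points}
Let $\Sigma$ be as in Proposition \ref{prop:crit}. We discard finitely many weights, including $k=0$ and those excluded in Proposition \ref{prop:countable}. Let $S$ be a component of dimension at least two of the Zariski closure of $\Sigma$ in the affinoid of Lemma \ref{lem:affinoid}. By \cite[Lemma 7.8.11]{BC} and resolution of singularities, there is a proper, surjective, generically finite map $\widetilde S\to S$ such that $\widetilde S$ is smooth and carries a family of Galois representations. The Sen polynomials at $v$ and $\bar v$ agree on $\widetilde S$.

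Let $s\in\widetilde S$ lie over a form in $\Sigma$, at a point where the map is quasi-finite. The locus where the representation at $v$ is crystalline with the weights of $s$ is a closed subspace \cite{Kis08}. Since $e_v\neq0$, it is cut out near $s$ by two equations. The same holds at $\bar v$. Proposition \ref{prop:countable} shows that
\begin{equation}\label{eq:isol}
s\text{ is isolated in each of the two crystalline loci.}
\end{equation}
Hence $\dim S=2$. Moreover, both local representations are generically irreducible. Otherwise one of them would have crystalline semisimplification along a curve of constant weight through $s$, again contradicting Proposition \ref{prop:countable}.

We remove from $\Sigma$ the forms on the components of dimension at most one, and those on the images of the reducible loci and of the loci where $\widetilde S\to S$ is not quasi-finite. By Lemma \ref{lem:affinoid} this removes boundedly many forms of each large weight. We call the points of the $\widetilde S$ over the remaining forms \emph{marked}.

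Let $\nabla,\nabla'$ be the connections at $v,\bar v$, formed with the same $n$. By Lemma \ref{lem:dwork} and compactness, the marked points are covered by finitely many affinoids on which both have normal forms. By subdividing and applying Lemma \ref{lem:step}(3) repeatedly, we may take all of these to be $N_0$-normal for one $N_0$.

Choose a unit $\kappa_*\in\Z_\ell$ whose square is not one of the finitely many critical values of $\kappa^2$. Over a small disc $B$ around $\kappa_*$, our affinoids become finite unions of products $C\times B$, where $C$ is a smooth connected affinoid curve and $\kappa$ is the projection to $B$. We call these products \emph{pieces}. At a marked point we have formal functions $\Theta=u^2+h\delta^2$ and $\Theta'=u'^2+h'\delta^2$ in $\C_\ell[[\delta,y]]$, where $y$ is a coordinate on $C$. By \eqref{eq:isol}, $\delta$ divides neither $u$ nor $u'$.

These formal functions describe the exponents nearby. Indeed, for any $m$ we may choose a gauge in which the matrix vanishes at the marked point and is independent of $z$ to order $m$. Consider the Gauss point of a bidisc of small radius $\varepsilon$ around the marked point, or of such a disc in its fibre. There $|\lambda-j^2|\geq|\lambda|$ for every integer $j$, and $|\lambda|$ is of the order of a fixed power of $\varepsilon$. For large $m$, Lemma \ref{lem:step}(2) shows that this Gauss point is regular, and that
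\begin{equation}\label{eq:approx}
\ell^{-2n}\theta^2=(\Theta\text{ truncated at order }m)+O(\varepsilon^{m/4}).
\end{equation}
The same holds for $\nabla'$.

In particular the fibre through a marked point has points which are regular for both connections. We now go through the pieces in turn. If a piece has no marked point over the current $B$, we discard it. Otherwise we shrink $B$ around the weight of such a point. In the end, each remaining piece contains a set $C^0\times B$ on which both connections are regular, with $C^0\subset C$ a disc. By Lemma \ref{lem:dich}, the common regular locus of every fibre is connected. Consequently:
\begin{itemize}
\item[(V)] An analytic tensor on the common regular locus of a piece which vanishes over infinitely many $\kappa\in B$ vanishes identically.
\end{itemize}

On this locus we consider the tensors
$$\Psi_a=(d\kappa\wedge d\theta')^2-a^2(d\kappa\wedge d\theta)^2,\qquad
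\Psi_*=\prod_{\pm,\pm}d(\pm\theta-\ell^n\kappa)\wedge d(\pm\theta'-\ell^n\kappa).$$

\begin{lemma}\label{lem:local}
If $\Psi_a=0$ on a piece for some $a\neq0$, then $e_v=a^2e_{\bar v}$ at all its marked points. If $\Psi_*=0$, then $e_v=e_{\bar v}$ at these points.
\end{lemma}

\begin{proof}
Letting $m\to\infty$ in \eqref{eq:approx}, we see that the identity holds formally at a marked point, with $\ell^{-n}\theta$ and $\ell^{-n}\theta'$ replaced by $\tau=\sqrt\Theta$ and $\tau'=\sqrt{\Theta'}$.

The two factors $u\pm\sqrt{-h}\,\delta$ of $\Theta$ differ by a unit times $\delta$, and $\delta$ divides neither. So they are coprime, and one of them has a non-zero linear term. Thus $\Theta$ has a simple prime factor other than $\delta$. It is therefore not a square in the fraction field of $\C_\ell[[\delta^{1/r},y]]$ for any $r$.

Suppose that $\Psi_*=0$, and choose signs so that $d(\tau-\delta)\wedge d(\tau'-\delta)=0$. Apply an automorphism over $\C_\ell[[\delta,y]]$ which negates $\tau$. If it fixed $\tau'$, we would obtain $d\delta\wedge d\tau'=0$. This is false, since $\Theta'$ is not constant modulo $\delta$. So it negates $\tau'$, and subtracting the two identities gives $d\delta\wedge d(\tau'-\tau)=0$. We are reduced to the first assertion with $a=1$.

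For that assertion, choose signs so that $b=\tau'-a\tau$ is killed by $\partial/\partial y$. Then $b$ is algebraic over $\C_\ell((\delta))$, and $2ab\tau=\Theta'-a^2\Theta-b^2$. By the second paragraph, $b=0$. Hence
$$(u'-au)(u'+au)=(a^2h-h')\delta^2 .$$
Both factors on the left are non-units. If $a^2h-h'$ were a unit, both would be divisible by $\delta$, and so would $u$. Thus $a^2h=h'$ at the marked point, and Lemma \ref{lem:theta} gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
In case (1), let $\kappa_0\in B\cap\Z_\ell$. For each large $J$ choose an even $k\asymp N_J^{1/2}$ with $|k+1-\kappa_0|=O(1/k)$. For infinitely many $J$, one piece contains marked points over $\gg k$ distinct forms of weight $k$. On $C$, the connections at $\kappa=k+1$ are perturbations of norm $O(1/k)$ of those at $\kappa_0$. Proposition \ref{prop:rigid} gives $a\in\Q^\times$ such that $\Psi_a$ vanishes over $\kappa_0$. There are uncountably many $\kappa_0$, so infinitely many of them give the same piece and the same $a$. We conclude by (V) and Lemma \ref{lem:local}.

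In case (2), identify $B$ with a disc of weights of $\cE$. For each piece let $\cE'$ be the fibre product of $\cE|_B$ and $C\times B$ over $X\times B$. By (F3), at an algebraic point of $\cE'$ each of the two $(\varphi,\Gamma)$-modules has an eigenvector for $\nabla_\Gamma$ with eigenvalue in $(1\pm\kappa)/2+\Z$. On our annulus, $t$ is a constant times $z^{\ell^n}(1+f)$ with $|f|<1$. If $B$ is small, we can multiply the eigenvector by a suitable power of $1+f$. This gives a section as in Lemma \ref{lem:step}(1), with
\begin{equation}\label{eq:leaf}
\vartheta\equiv\pm\ell^n\kappa\pmod\Z .
\end{equation}

Fix $\kappa_0\in B\cap\Z_\ell$, and take $j$ so large that the cells of level $j$ over $\kappa_0$ avoid the boundaries of the curves $C$. Shrink $B$ around $\kappa_0$ until the normal forms of levels up to $j$ remain valid over $B$ and its radius is less than $N_j^{-1000}$. By \eqref{eq:leaf} and Lemma \ref{lem:step}(1), $\cE'$ lies in the product of these cells with $B$. So the affinoid morphism $\cE'\to\cE|_B$ has no boundary, and is therefore finite. Its image is a union of components and a discrete set.

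Consider the components of $\cE|_B$ covered by no piece. Outside a discrete set they contain only forms that were removed from $\Sigma$, hence boundedly many in each large weight. They therefore have finite total degree. So one piece covers a union of components of infinite degree. That piece has marked points over unboundedly many forms of a single weight.

For all but countably many algebraic $\kappa_1\in B\setminus\Z_\ell$, the curves in $\cE'$ have infinitely many points over $\kappa_1$. These give infinitely many points of $C$, by (F1) and (F3), because a representation has at most two triangulations when $\kappa_1\notin\Z$. By \eqref{eq:leaf} and Lemma \ref{lem:step}(1), they avoid the cells over $\kappa_1$ of one sufficiently large level, for both connections. They thus lie in a compact subset of the common regular locus of the fibre.

Along the curve through each of these points, $\theta$ and $\theta'$ are congruent to $\pm\ell^n\kappa$ modulo $\Z$. So for suitable signs, $\pm\theta-\ell^n\kappa$ and $\pm\theta'-\ell^n\kappa$ are locally constant on that curve, and $\Psi_*$ vanishes at the point. Having infinitely many zeros in a compact set, $\Psi_*$ vanishes over $\kappa_1$. We conclude by (V) and Lemma \ref{lem:local}.
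\end{proof}

\end{document}
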